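\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,algorithm,algorithmic,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}{Fact}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Ent}{\mathsf{H}}
\newcommand{\NSW}{\mathrm{NSW}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\per}{\mathrm{per}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\allowdisplaybreaks

\title{\bfseries An $(e+\eps)$-Approximation Algorithm for\\ Nash Social Welfare with XOS Valuations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider dividing indivisible goods among $n$ agents with XOS valuations so as to maximize Nash social welfare ($\NSW$), the geometric mean of the agents' values. The valuations are accessed by demand and XOS queries. In this model, Barman, Krishna, Kulkarni, and Narang obtained an $O(n^{53/54})$-approximation and ruled out ratios below $e/(e-1)\approx1.582$. Later work achieved constant ratios, the first of them about $375{,}000$.

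We improve both the upper and the lower bound. For every fixed $\eps>0$, we give a randomized polynomial-time $(e+\eps)$-approximation algorithm. Its analysis also shows that the logarithmic configuration LP has integrality gap at most $e$. We then prove that any constant ratio below $2^{\ln2}\approx1.617$ requires exponentially many queries. Hence the ratio $e/(e-1)$, which is optimal for utilitarian welfare under XOS valuations, is unattainable for $\NSW$.
\end{abstract}

\section{Introduction}
A planner who divides indivisible goods has to trade total value against the position of the worst-off agents. Nash social welfare ($\NSW$), the geometric mean of the values that the agents receive, is a standard way of doing so. It rewards efficiency, penalizes inequality, and ranks allocations independently of the units in which each agent reports her values.

This paper concerns $\NSW$ maximization when each valuation is XOS, that is, a maximum of nonnegative additive functions. The class contains all monotone submodular valuations and is contained in the subadditive ones. For utilitarian welfare its approximability is settled: with demand queries the optimal ratio is $e/(e-1)$ \cite{DNS10,Fei09}. For $\NSW$ the known bounds have been much further apart.

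\paragraph{Computational results for $\NSW$ maximization.}
With value queries alone, an $O(n)$-approximation is available for $n$ agents with subadditive valuations \cite{BBKS20,CGM21}, and this is essentially optimal even for XOS valuations \cite{BBKS20}. Barman, Krishna, Kulkarni, and Narang \cite{BKKN} showed that demand and XOS queries permit the ratio $O(n^{53/54})$. They also proved that beating $e/(e-1)$ takes exponentially many queries.

Dobzinski, Li, Rubinstein, and Vondr\'ak \cite{DLRV} obtained the first constant ratio, about $375{,}000$. Chen, Feng, Hu, Li, and Zhang \cite{CFHLZ} recently treated agents with arbitrary weights, with a ratio that becomes an unspecified constant for equal weights. Both results cover subadditive valuations and need only demand queries. Chen et al.\ also report an $O(1)$-approximation for XOS valuations, with demand and XOS queries, by Kulkarni, Murhekar, Rivkin, and Khuller; we know that work only through their account, which gives no value for the constant. To our knowledge, $e/(e-1)$ has remained the best lower bound for XOS valuations and equal weights.

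\subsection{Our Results and Techniques}
\noindent{\bf Main Result.} For every fixed $\eps>0$, an $(e+\eps)$-approximation to the optimal $\NSW$ under XOS valuations can be computed in polynomial time, with high probability, using demand and XOS queries.
\medskip

The algorithm rounds a configuration LP. Each agent draws a bundle together with one good in it, her \emph{anchor}, and the draws are correlated so that the anchors are distinct. Every agent keeps her anchor, and the other goods are raffled among the agents who drew them. A good serves as anchor in proportion to its contribution to the bundle. The anchor is therefore both a guarantee of positive value and a sample that measures how contested the bundle is. An entropy argument turns this into a bound on the logarithm of $\NSW$.

The same argument bounds the integrality gap of the logarithmic configuration LP by $e$ (Corollary~\ref{cor:gap}). Even for submodular valuations the best earlier bound we know is $3.45$ \cite{BFHLZ}, although that bound also allows unequal weights.

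It is natural to guess that the optimal ratio is $e/(e-1)$, as for utilitarian welfare. We disprove this: ratios below $2^{\ln2}\approx1.617$ require exponentially many queries (Theorem~\ref{thm:lower}). We do not determine the optimal ratio, which by our two theorems lies in $[2^{\ln2},e]$.

\subsection{Additional Related Work}
For additive valuations, Cole and Gkatzelis \cite{CG15} gave the first constant ratio. It was improved to $e^{1/e}+\eps$ \cite{BKV18} and recently to slightly below $e^{1/e}$ \cite{Vis26}. For submodular valuations and value queries, the ratio has gone from $380$ \cite{LV21} to $4+\eps$ \cite{GHLVV} and then to $3.56+\eps$ \cite{BFHLZ}.

Several of our ingredients come from earlier work. The logarithmic configuration LP is due to Feng and Li \cite{FL24}. Anari, Oveis Gharan, Saberi, and Singh \cite{AGSS} obtained the ratio $e$ for additive valuations by expanding the Nash product over matchings and applying a van der Waerden-type inequality. Random matchings of large goods appear in \cite{AS10,FHLZ}. Closest to our rounding is that of Chen et al.\ \cite{CFHLZ}. They match the most valuable good of each configuration by a maximum-entropy distribution, and charge conflicts with a good against the odds that it is matched. We use both ideas. What we add are the proportional anchors, the raffle and its entropy analysis, and a modified LP that demand queries can solve with negligible loss.

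Our lower bound hides a random clause from the demand oracle, as is done in \cite{BDO12} for budgeted maximization and in \cite{CFHLZ} for max-min and weighted objectives. It also uses the standard product construction behind the $e/(e-1)$ gap for welfare (see \cite{Fei09}). The constant $2^{\ln2}$ appeared earlier in \cite{BFHLZ}, as an integrality gap for \emph{weighted} submodular instances.

\section{Notation and Preliminaries}
An instance has agents $[n]$, goods $[m]$, and valuations $v_i(S)=\max_{f\in\mathcal F_i}f(S)$. The members of $\mathcal F_i$ are additive functions, called \emph{clauses}. For any vector $p$ indexed by goods, write $p(S)=\sum_{g\in S}p_g$. An \emph{XOS query} at $S$ returns a clause $f\in\mathcal F_i$ with $f(S)=v_i(S)$, and so also reveals $v_i(S)$. A \emph{demand query} at prices $p$ returns a set maximizing $v_i(S)-p(S)$.

We assume that clauses have nonnegative integer coefficients, and fix an integer $B\ge1$ with $\ln v_i([m])\le B$ for all $i$. Polynomial time means polynomial in $n$, $m$, and $B$. \emph{With high probability} means with probability at least $1-2^{-\ell}$ for any prescribed integer $\ell\ge1$, at the cost of a factor polynomial in $\ell$ in the running time.

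An allocation $\mathcal Q=(Q_1,\dots,Q_n)$ is a partition of $[m]$, and $\NSW(\mathcal Q)=(\prod_iv_i(Q_i))^{1/n}$. Let $\mathcal N=(N_1,\dots,N_n)$ maximize $\NSW$. The allocation $\mathcal Q$ is an \emph{$\alpha$-approximation} if $\NSW(\mathcal Q)\ge\NSW(\mathcal N)/\alpha$. Every allocation is optimal when $\NSW(\mathcal N)=0$, so we exclude that case and put
\[
\OPT=\sum_i\ln v_i(N_i)\in[0,nB].
\]
We write $\Ent$ for Shannon entropy with natural logarithms, and set $h(q)=-(1-q)\ln(1-q)$ and $0\ln0=0$. The concavity of the logarithm gives, for any probability vector $\pi$ and any nonnegative vector $u$ that is positive on the support of $\pi$,
\begin{equation}\label{eq:jensen}
\ln\sum_ju_j\ \ge\ \sum_j\pi_j\ln\frac{u_j}{\pi_j}.
\end{equation}
We rely on three known results.

\begin{fact}[van der Waerden bound, in the form of \cite{Gur08}]\label{fact:vdw}
Every nonnegative $N\times N$ matrix $A$ satisfies $\per(A)\ge\frac{N!}{N^N}\inf_{x>0}\prod_i(Ax)_i/\prod_jx_j$.
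\end{fact}

\begin{fact}[\cite{JSV04}]\label{fact:jsv}
Let $A$ be a nonnegative rational matrix with $\per(A)>0$. The distribution on permutations $\sigma$ proportional to $\prod_iA_{i,\sigma(i)}$ can be sampled, within total variation distance $\delta$, in time polynomial in $1/\delta$ and the encoding length of $A$.
\end{fact}

\begin{fact}[ellipsoid method {\cite[Chapter 6]{GLS}}]\label{fact:gls}
Suppose a routine returns, for every rational point, a violated inequality of a given rational linear system. Then the ellipsoid method finds an infeasible subsystem among the returned inequalities, in oracle time polynomial in the dimension and the maximum encoding length of an inequality.
\end{fact}

\section{Algorithm and Technical Overview}
Fix $\eps\in(0,1/2]$ with $1/\eps$ an integer. Algorithm~\ref{alg:main} has three phases, which Section~\ref{sec:phases} specifies in full.

\begin{algorithm}[ht]
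\caption{Anchored rounding for Nash social welfare}\label{alg:main}
\textbf{Input:} Demand and XOS oracles for $v_1,\dots,v_n$, and the parameter $\eps$\\
\textbf{Output:} An allocation $\mathcal Q$
\begin{algorithmic}[1]
\STATE Compute a feasible solution $y$ of \eqref{eq:lp} of value at least $\OPT-6\eps n$
\STATE Add dummy goods, and compute the target marginals $b$ in \eqref{eq:target}\label{step:start}
\STATE Find a product-form distribution on anchorings whose marginals are close to $b$
\FOR{$4\ell B/\eps$ independent trials}
\STATE Sample an anchoring $(c_i,\sigma(i))_{i\in[n]}$, and give the good $\sigma(i)$ to agent $i$
\STATE Raffle every other requested good, using the tickets in \eqref{eq:tickets}
\STATE Discard the dummy goods and assign all leftover goods arbitrarily
\ENDFOR
\RETURN the allocation with the largest $\NSW$ among the trials\label{step:end}
\end{algorithmic}
\end{algorithm}

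\paragraph{Phase I.} Solving the logarithmic configuration LP calls for maximizing $\ln v_i(S)-p(S)$, which is not a demand query. Demand queries can, however, maximize the ratio $v_i(S)/(1+p(S))$. We enlarge the LP so that this suffices: a configuration may use some goods at a reduced load, in return for a lower objective coefficient.

\paragraph{Phase II.} We sample configurations and distinct anchors from a product-form distribution. Only two properties of it enter the analysis. Its entropy is large, and conditioning on one agent's anchor has a bounded effect on which other goods are anchors.

\paragraph{Phase III.} The remaining goods are raffled. The tickets are chosen so that the total loss from contention is at most $\sum_gh(q_g)+\eps n$, where $q_g$ is the probability that $g$ is an anchor. The entropy bound of Phase II contributes $\sum_gh(q_g)-n$. The sums cancel, leaving a loss of about one per agent in the logarithm, which is a factor of $e$.

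\begin{theorem}[Main Result]\label{thm:main}
For every fixed $\eps$, Algorithm~\ref{alg:main} runs in polynomial time given demand and XOS oracles. With high probability it returns an $e^{1+10\eps}$-approximation to the optimal Nash social welfare.
\end{theorem}

The exponent in the running time is $O(1/\eps^2)$. Section~\ref{sec:analysis} proves Theorem~\ref{thm:main}, and Section~\ref{sec:lower} proves the following.

\begin{theorem}\label{thm:lower}
For every $\eps>0$ there are an integer $n$ and a constant $\gamma>0$ such that the following holds for all large $m$. No randomized algorithm making at most $e^{\gamma m}$ value, demand, and XOS queries returns a $(2^{\ln2}-\eps)$-approximation with probability at least $1/2$ on every XOS instance with $n$ agents and $m$ goods. This remains true if all clause coefficients lie in $\{0,1\}$.
\end{theorem}

\section{Phases of Algorithm \ref{alg:main}}\label{sec:phases}

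\subsection{Phase I: A Configuration LP with Discounts}
\begin{definition}
A \emph{configuration} $c$ of agent $i$ consists of a clause $f_c\in\mathcal F_i$, a number $\kappa_c\in\{1,1+\eps,1+2\eps,\dots,1+m\}$, and a nonempty set $S_c$ of goods on which $f_c$ is positive. The set $S_c$ is partitioned into \emph{full} goods $F_c$ and \emph{discounted} goods $D_c$.
\end{definition}
Let $\C_i$ be the set of configurations of agent $i$; configurations of different agents are regarded as distinct. Put $V_c=f_c(S_c)$. The \emph{share} of $g\in S_c$ is $a_{cg}=f_c(g)/V_c$, and $a_{cg}=0$ for other goods. The \emph{score} and the \emph{loads} of $c$ are
\[
s_c=\ln V_c-\ln\kappa_c+1-\frac1{\kappa_c},\qquad
\lambda_{cg}=\begin{cases}1&g\in F_c,\\ 1/\kappa_c+(1+1/\eps)\,a_{cg}&g\in D_c,\\ 0&g\notin S_c.\end{cases}
\]
Note that $\lambda_{cg}\ge a_{cg}$ and $s_c\le\ln V_c\le B$. Our linear program is
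\begin{equation}\label{eq:lp}
\max\ \val(y)=\sum_cy_cs_c\quad\text{s.t.}\quad\sum_{c\in\C_i}y_c=1\ \ \forall i,\qquad\sum_cy_c\lambda_{cg}\le1\ \ \forall g,\qquad y\ge0.\tag{LP}
\end{equation}
Configurations with $D_c=\emptyset$ and $\kappa_c=1$ are those of the usual logarithmic configuration LP.

\begin{lemma}\label{lem:price}
Given an agent $i$ and rational prices $p\ge0$, one can compute in polynomial time a list of configurations in $\C_i$, one of which satisfies
\[
s_c-\lambda_c\cdot p\ \ge\ \max_T\big(\ln v_i(T)-p(T)\big)-4\eps .
\]
\end{lemma}
\begin{proof}
Call $g$ \emph{expensive} if $p_g>\eps^2$, and \emph{cheap} otherwise. Let $T$ attain the maximum, and let $f\in\mathcal F_i$ satisfy $f(T)=v_i(T)$. Suppose $g\in T$ has $a:=f(g)/f(T)\le1/2$. Then $v_i(T\setminus\{g\})\ge(1-a)v_i(T)$, so the optimality of $T$ gives $p_g\le-\ln(1-a)\le2a$. At most one good has $a>1/2$. Hence $T$ contains at most $1+2/\eps^2$ expensive goods.

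Enumerate all sets $J$ of at most $1+2/\eps^2$ expensive goods, and all integer powers $t$ of $1+\eps$ in $[\frac1{2m+2},v_i([m])]$. For each pair, make a demand query with price $0$ on $J$, price $tp_g$ on each cheap good $g$, and price $v_i([m])+1$ elsewhere. The answer $U$ contains no expensive good outside $J$. If $v_i(U)>0$, add a configuration $c$ to the list, where $f_c$ is the answer to an XOS query at $U$ and
\[
S_c=\{g\in U:f_c(g)>0\},\quad F_c=S_c\cap J,\quad D_c=S_c\setminus J,\quad \kappa_c=1+\eps\lceil p(D_c)/\eps\rceil .
\]

Consider the choice in which $J$ is the set of expensive goods of $T$. The number $\tau=v_i(T)/(1+p(T\setminus J))$ lies in $[\frac1{m+1},v_i([m])]$, so some enumerated $t$ lies in $[\tau/(1+\eps),\tau]$. For this pair,
\[
v_i(U)-t\,p(U\setminus J)\ \ge\ v_i(T)-t\,p(T\setminus J)\ \ge\ t,
\]
and thus $V_c=v_i(U)\ge t(1+p(D_c))$. Discounted goods are cheap and shares sum to one, so $\lambda_c\cdot p\le p(J)+p(D_c)/\kappa_c+2\eps$. Using $1+p(D_c)\le\kappa_c\le1+p(D_c)+\eps$, we obtain
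\begin{align*}
s_c-\lambda_c\cdot p&\ge\ln\frac{V_c}{\kappa_c}+1-\frac{1+p(D_c)}{\kappa_c}-p(J)-2\eps\\
&\ge\ln t-p(J)-3\eps\ \ge\ \ln\tau-p(J)-4\eps .
\end{align*}
Finally, $\ln\tau\ge\ln v_i(T)-p(T\setminus J)$.
\end{proof}

The ellipsoid method now gives the next lemma; see Appendix~\ref{app:lp}.

\begin{lemma}\label{lem:lp}
A rational feasible solution $y$ of \eqref{eq:lp} with $\val(y)\ge\OPT-6\eps n$ can be computed, as an explicit list of its nonzero entries, in polynomial time.
\end{lemma}

\subsection{Phase II: Sampling Anchors}
We first create a little slack, so that sampling errors do no harm. Let $\eta=\eps/(4nB)$. Give each agent a private dummy good, and a dummy configuration whose only good is that one, with value $1$, full load, and $\kappa=1$. Its score is $0$. Let $G$ be the resulting set of $m+n$ goods. Let $\bar y$ equal $(1-\eta)y$ on real configurations and $\eta$ on dummy ones. Then $\bar y$ satisfies the constraints of \eqref{eq:lp}, with total load at most $1-\eta$ on every good of $G$.

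Let $\cE=\{(c,g):\bar y_c>0,\ g\in S_c\}$, and define
\begin{equation}\label{eq:target}
b_{cg}=\bar y_ca_{cg},\qquad q_g=\sum_cb_{cg},\qquad z_g=\frac1{1-q_g}.
\end{equation}
The entries of $b$ that belong to one agent sum to one, so $\sum_gq_g=n$. Since $a_{cg}\le\lambda_{cg}$, we have $q_g\le1-\eta$.

\begin{definition}
An \emph{anchoring} chooses for each agent $i$ a pair $(c_i,\sigma(i))\in\cE$, with $c_i$ one of her configurations, such that the \emph{anchors} $\sigma(1),\dots,\sigma(n)$ are distinct. A distribution on anchorings has \emph{product form} if it is proportional to $\prod_iw_{c_i,\sigma(i)}$ for some positive weights $w\in\mathbb R^{\cE}$.
\end{definition}
We write $\mathbf c=(c_1,\dots,c_n)$. For a distribution on anchorings, $\beta_{cg}$ denotes the probability that $(c,g)$ is chosen. We put $\beta_c=\sum_g\beta_{cg}$ and $r_g=\sum_c\beta_{cg}$, so $r_g$ is the probability that $g$ is an anchor. The following lemma is an instance of the known link between sampling and maximum-entropy distributions \cite{SV14}; Appendix~\ref{app:fit} gives a direct proof.

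\begin{lemma}\label{lem:fit}
For any $\delta\in(0,1)$ one can find, with high probability, rational weights whose product-form distribution satisfies $\|\beta-b\|_1\le\delta$. This distribution can be sampled within total variation distance $\delta$. Both tasks take time polynomial in $m$, $1/\delta$, and the encoding length of $b$.
\end{lemma}

We now prove the two properties of product-form distributions that we need. Let $A_{ig}$ be the sum of $w_{cg}$ over the configurations $c$ of agent $i$. For $I\subseteq[n]$ and $G'\subseteq G$, let $Z(I,G')$ be the sum of $\prod_{i\in I}A_{i,\sigma(i)}$ over all injections $\sigma:I\to G'$.

\begin{lemma}\label{lem:entropy}
Every product-form distribution satisfies
\[
\Ent(\mathbf c,\sigma)\ \ge\ -\sum_{(c,g)\in\cE}\beta_{cg}\ln\beta_{cg}+\sum_{g\in G}h(r_g)-n .
\]
\end{lemma}
\begin{proof}
Let $N=m+n$ and $Z=Z([n],G)$. Append $m$ rows of ones to $A$. The resulting $N\times N$ matrix $\bar A$ has permanent $m!\,Z$. Define $P_{ig}=\Pr\{\sigma(i)=g\}$ for $i\le n$, and $P_{ig}=(1-r_g)/m$ in the appended rows. Since $\sum_gr_g=n$, the matrix $P$ is doubly stochastic. Applying \eqref{eq:jensen} to each row shows that, for all $x>0$,
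\[
\sum_i\ln(\bar Ax)_i\ \ge\ \sum_{i,g}P_{ig}\ln\frac{\bar A_{ig}}{P_{ig}}+\sum_g\ln x_g .
\]
The appended rows contribute $m\ln m+\sum_gh(r_g)$ to the double sum. By Fact~\ref{fact:vdw},
\[
\ln Z\ \ge\ \ln\frac{N!/N^N}{m!/m^m}+\sum_gh(r_g)+\sum_{i\le n}\sum_gP_{ig}\ln\frac{A_{ig}}{P_{ig}} .
\]
Raising $k$ by one multiplies $k!/k^k$ by $(k/(k+1))^k\ge1/e$, so the first term is at least $-n$. Apply \eqref{eq:jensen} to each sum $A_{ig}=\sum_cw_{cg}$, with probabilities $\beta_{cg}/P_{ig}$. This shows that the last term is at least $\sum_{c,g}\beta_{cg}\ln(w_{cg}/\beta_{cg})$. The lemma follows because $\Ent(\mathbf c,\sigma)=\ln Z-\sum_{c,g}\beta_{cg}\ln w_{cg}$.
\end{proof}

\begin{lemma}\label{lem:cond}
In a product-form distribution, if $\beta_{cg}>0$, $r_g<1$, and $g'\ne g$, then
\[
\Pr\{g'\text{ is an anchor}\mid(c,g)\text{ is chosen}\}\ \le\ \frac{r_{g'}}{1-r_g}.
\]
\end{lemma}
\begin{proof}
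Let $c$ belong to agent $k$, and put $I=[n]\setminus\{k\}$. We first show, by the classical exchange along alternating paths (cf.\ \cite{HL72}), that every good $j$ satisfies
\begin{equation}\label{eq:swap}
Z([n],G\setminus\{j\})\,Z(I,G)\ \le\ Z(I,G\setminus\{j\})\,Z([n],G).
\end{equation}
Take a matching $\sigma$ of $[n]$ that avoids $j$, and a matching $\tau$ of $I$. In their multigraph union, $k$ has degree one and every other agent has degree two. So the component of $k$ is a path that ends at a good, and every good on it is used by $\sigma$. Exchange the edges of $\sigma$ and $\tau$ along this path. The result is a matching of $I$ that avoids $j$ and a matching of $[n]$. The union is unchanged, so the map preserves the product of the weights and can be inverted. This proves \eqref{eq:swap}.

Let $\nu$ be the distribution on injections $\tau:I\to G$ proportional to $\prod_{i\in I}A_{i,\tau(i)}$. Inequality \eqref{eq:swap} says that $\nu\{j\text{ is used}\}\le r_j$ for all $j$. Given that $(c,g)$ is chosen, the other anchors are distributed as $\nu$ conditioned on $g$ being unused. The probability in the lemma is therefore at most $\nu\{g'\text{ is used}\}/\nu\{g\text{ is unused}\}\le r_{g'}/(1-r_g)$.
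\end{proof}

\subsection{Phase III: Raffling the Remaining Goods}
Configuration $c$ holds $\omega_{cg}\in(0,1]$ \emph{tickets} for each good $g\in S_c$, where
\begin{equation}\label{eq:tickets}
\omega_{cg}=\begin{cases}z_g/\Theta_c&g\in F_c,\\1/\Theta_c&g\in D_c,\end{cases}
\qquad
\Theta_c=\big(1+q(D_c)\big)\Big(1+\sum_{g\in D_c}a_{cg}(z_g-1)\Big)\prod_{g\in F_c}z_g .
\end{equation}
Given an anchoring, agent $i$ \emph{requests} the goods in $S_{c_i}$. For a requested good $g$ and a requester $i$, put
\[
\Omega_g=\sum_{k:\,g\in S_{c_k}}\omega_{c_k,g},\qquad x_{ig}=\omega_{c_i,g}/\Omega_g .
\]
These numbers depend on $\mathbf c$ but not on $\sigma$. Each agent receives her anchor. Every other requested good $g$ goes, independently, to requester $i$ with probability $x_{ig}$. Let $W=(W_1,\dots,W_n)$ be the resulting bundles, and let
\[
X=\sum_i\ln f_{c_i}(W_i).
\]
Since $\sigma(i)\in W_i\subseteq S_{c_i}$, we always have $0\le X\le nB$.

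\begin{lemma}\label{lem:raffle}
For every distribution on anchorings,
\[
\E[X]\ \ge\ \Ent(\sigma\mid\mathbf c)+\E\sum_i\ln\big(f_{c_i}(\sigma(i))\,x_{i,\sigma(i)}\big).
\]
\end{lemma}
\begin{proof}
Condition on $(\mathbf c,W)$. The product $\prod_if_{c_i}(W_i)$ expands into one term $\prod_if_{c_i}(g_i)$ for each tuple in $W_1\times\dots\times W_n$, and $\sigma$ is such a tuple. Apply \eqref{eq:jensen} with the conditional law of $\sigma$, and take expectations:
\[
\E[X]\ \ge\ \Ent(\sigma\mid\mathbf c,W)+\E\sum_i\ln f_{c_i}(\sigma(i)).
\]
The chain rule gives $\Ent(\sigma\mid\mathbf c,W)=\Ent(\sigma\mid\mathbf c)+\Ent(W\mid\mathbf c,\sigma)-\Ent(W\mid\mathbf c)$. Moreover,
\[
\Ent(W\mid\mathbf c,\sigma)=-\E\sum_i\sum_{g\in W_i\setminus\{\sigma(i)\}}\ln x_{ig},
\qquad
\Ent(W\mid\mathbf c)\le-\E\sum_i\sum_{g\in W_i}\ln x_{ig}.
\]
The equality holds by the definition of the raffle. The inequality bounds entropy by cross-entropy with the distribution that raffles \emph{all} requested goods according to $x$. Hence $\Ent(W\mid\mathbf c,\sigma)-\Ent(W\mid\mathbf c)\ge\E\sum_i\ln x_{i,\sigma(i)}$, as required.
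\end{proof}

\section{Approximation Guarantee for Nash Social Welfare}\label{sec:analysis}
We first bound $\E[X]$ by an explicit function $\Phi$ of the marginals. We then evaluate $\Phi$ at the target $b$, and finally account for the sampling errors.

\subsection{A Bound in Terms of the Marginals}
Keep the tickets fixed as in \eqref{eq:tickets}. For marginals $\beta$ with all $r_g<1$, define
\[
\Phi(\beta)=\sum_{(c,g)\in\cE}\beta_{cg}\ln\frac{f_c(g)\,\omega_{cg}\,\beta_c}{\beta_{cg}}+\sum_{g\in G}h(r_g)-\Gamma(\beta),
\]
where
\[
\Gamma(\beta)=\sum_{(c,g)\in\cE}\beta_{cg}\Big(\omega_{cg}+\sum_{g'\in S_c\setminus\{g\}}\frac{\omega_{cg'}\,r_{g'}}{1-r_g}\Big).
\]

\begin{lemma}\label{lem:phi}
Every product-form distribution with all $r_g<1$ satisfies $\E[X]\ge\Phi(\beta)$.
\end{lemma}
\begin{proof}
Subadditivity of entropy gives $\Ent(\mathbf c)\le-\sum_c\beta_c\ln\beta_c$. Together with Lemma~\ref{lem:entropy}, this yields
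\[
\Ent(\sigma\mid\mathbf c)\ \ge\ \sum_{c,g}\beta_{cg}\ln\frac{\beta_c}{\beta_{cg}}+\sum_gh(r_g)-n .
\]
Next, count the tickets on the anchors according to who holds them:
\[
\sum_i\Omega_{\sigma(i)}=\sum_k\sum_{g'\in S_{c_k}}\omega_{c_k,g'}\,\mathbf 1\{g'\text{ is an anchor}\}.
\]
Condition the $k$th summand on the pair chosen by agent $k$. Lemma~\ref{lem:cond} then gives $\E\sum_i\Omega_{\sigma(i)}\le\Gamma(\beta)$. Since $-\ln\Omega\ge1-\Omega$,
\[
\E\sum_i\ln x_{i,\sigma(i)}\ \ge\ \sum_{c,g}\beta_{cg}\ln\omega_{cg}+n-\Gamma(\beta).
\]
Substituting the first and last displays into Lemma~\ref{lem:raffle} proves the claim.
\end{proof}

\subsection{Evaluating the Bound at the LP Solution}
At $\beta=b$ we have $\beta_c=\bar y_c$ and $r_g=q_g$. We will use the identity $q_gz_g=z_g-1$.

\begin{lemma}\label{lem:gamma}
$\Gamma(b)\le n$.
\end{lemma}
\begin{proof}
Fix $c$ and omit it from the subscripts. For $g\in S$, put $R_g=\omega_g+z_g\sum_{g'\in S\setminus\{g\}}\omega_{g'}q_{g'}$. Also put $\Pi=(1+q(D))\prod_{g\in F}z_g$. Recall that $1+\sum_jt_j\le\prod_j(1+t_j)$ for nonnegative $t_j$. For $g\in F$, this gives
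\[
\Theta R_g=z_g\Big(1+\sum_{g'\in F\setminus\{g\}}(z_{g'}-1)+q(D)\Big)\le\Pi .
\]
For $g\in D$, it gives
\[
\Theta R_g=1+z_g\Big(\sum_{g'\in F}(z_{g'}-1)+q(D\setminus\{g\})\Big)\le z_g\Pi .
\]
Averaging with the shares, $\Theta\sum_ga_gR_g\le\Pi\big(1+\sum_{g\in D}a_g(z_g-1)\big)=\Theta$. So configuration $c$ contributes at most $\bar y_c$ to $\Gamma(b)$, and $\sum_c\bar y_c=n$.
\end{proof}

\begin{lemma}\label{lem:target}
$\Phi(b)\ge\val(\bar y)-(1+\eps)n$.
\end{lemma}
\begin{proof}
We have $f_c(g)\bar y_c/b_{cg}=V_c$. By Lemma~\ref{lem:gamma},
\begin{equation}\label{eq:phib}
\Phi(b)\ \ge\ \sum_c\bar y_c\Big(\ln V_c+\sum_{g\in S_c}a_{cg}\ln\omega_{cg}\Big)+\sum_gh(q_g)-n .
\end{equation}
The definition of the tickets gives
\[
-\sum_{g\in S_c}a_{cg}\ln\omega_{cg}=\sum_{g\in F_c}(1-a_{cg})\ln z_g+\ln\big(1+q(D_c)\big)+\ln\Big(1+\sum_{g\in D_c}a_{cg}q_gz_g\Big).
\]
Bound the middle term using $\ln t\le\ln\kappa_c-1+t/\kappa_c$ and $q_g\le\ln z_g$. Bound the last term using $\ln(1+t)\le t$. The bracket in \eqref{eq:phib} is then at least
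\[
s_c-\sum_{g\in F_c}(1-a_{cg})\ln z_g-\sum_{g\in D_c}\Big(\frac{\ln z_g}{\kappa_c}+a_{cg}q_gz_g\Big).
\]
Multiply by $\bar y_c$, sum over $c$, and collect the subtracted terms by good. Good $g$ is charged $\mu_g\ln z_g+\mu'_gq_gz_g$, where
\[
\mu_g=\sum_{c:\,g\in F_c}\bar y_c(1-a_{cg})+\sum_{c:\,g\in D_c}\frac{\bar y_c}{\kappa_c},\qquad\mu'_g=\sum_{c:\,g\in D_c}\bar y_ca_{cg}.
\]
The load constraint at $g$ says that $\mu_g+\mu'_g/\eps=\sum_c\bar y_c(\lambda_{cg}-a_{cg})\le1-q_g$. Hence the charge to $g$ is at most $h(q_g)+\eps q_g$. The terms $h(q_g)$ cancel in \eqref{eq:phib}, and $\sum_gq_g=n$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
\begin{lemma}\label{lem:round}
Given any rational feasible solution $y$ of \eqref{eq:lp}, Steps \ref{step:start}--\ref{step:end} of Algorithm~\ref{alg:main} run in time polynomial in $n$, $m$, $B$, $1/\eps$, and the encoding length of $y$. With high probability they return an allocation with $\sum_i\ln v_i(Q_i)\ge\val(y)-(1+4\eps)n$.
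\end{lemma}
\begin{proof}
Suppose $\|\beta-b\|_1\le\delta\le\eta/2$. Then each of $\beta_{cg}$, $\beta_c$, and $r_g$ is within $\delta$ of its value at $b$, and $1-r_g\ge\eta/2$. The function $\Phi$ is a sum of polynomially many terms of three kinds.
\begin{itemize}
\item The terms $\beta_{cg}\ln(f_c(g)\omega_{cg})$ are linear. Their coefficients are polynomially bounded, because $1\le f_c(g)\le e^B$ and $\eta^{m+1}/(m+1)\le\omega_{cg}\le1$.
\item The terms $\pm t\ln t$, with $t\in\{\beta_{cg},\beta_c,1-r_g\}$, each change by at most $2\sqrt\delta$, because $|1+\ln t|\le t^{-1/2}$ on $(0,1]$.
\item The terms of $\Gamma$ each change by $O(\delta/\eta^2)$.
\end{itemize}
So an inverse-polynomial $\delta\le\eta/2$ ensures $\Phi(\beta)\ge\Phi(b)-\eps n$. The algorithm applies Lemma~\ref{lem:fit} with this $\delta$. We also have $\val(\bar y)=(1-\eta)\val(y)\ge\val(y)-\eps n$, since $\val(y)\le nB$. Lemmas~\ref{lem:phi} and~\ref{lem:target} now give
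\[
\E[X]\ \ge\ \val(y)-(1+3\eps)n .
\]

Since $0\le X\le nB$, the event $X\ge\E[X]-\eps n$ has probability at least $\eps/B$. Some dummy configuration is chosen with probability at most $n\eta+\delta$, and the sampler changes probabilities by at most $\delta$. These errors total at most $\eps/(2B)$. Thus, with probability at least $\eps/(2B)$, a trial chooses no dummy and has $X\ge\val(y)-(1+4\eps)n$. In such a trial $v_i(W_i)\ge f_{c_i}(W_i)$ for all $i$, so its allocation meets the bound. All $4\ell B/\eps$ trials fail with probability at most $e^{-2\ell}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemmas~\ref{lem:lp} and~\ref{lem:round}, the algorithm runs in polynomial time and, with high probability, achieves $\sum_i\ln v_i(Q_i)\ge\OPT-(1+10\eps)n$. Divide by $n$ and exponentiate.
\end{proof}

\begin{corollary}[integrality gap]\label{cor:gap}
Suppose each agent $i$ has a distribution $(y_{i,S})_S$ over bundles of positive value, and $\sum_i\sum_{S\ni g}y_{i,S}\le1$ for every good $g$. Then
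\[
\NSW(\mathcal N)\ \ge\ \frac1e\exp\Big(\frac1n\sum_{i,S}y_{i,S}\ln v_i(S)\Big).
\]
\end{corollary}
\begin{proof}
The exponent is linear in $y$, so we may assume that $y$ is a vertex of the feasible polytope, and hence rational. Turn each pair $(i,S)$ into a configuration with $f_c(S)=v_i(S)$, $F_c=\{g\in S:f_c(g)>0\}$, $D_c=\emptyset$, and $\kappa_c=1$. Its score is $\ln v_i(S)$. The resulting solution is feasible for \eqref{eq:lp} for every $\eps$. Apply Lemma~\ref{lem:round} and let $\eps\to0$.
\end{proof}

\section{Query Lower Bound for $\NSW$}\label{sec:lower}
We construct \emph{baseline} valuations under which every allocation has low $\NSW$, and add to each a random hidden clause. The goods form two pools. A baseline clause draws nearly all its value from one pool, whereas a hidden clause draws on both. Even so, at any fixed prices some baseline clause is very likely to be at least as profitable as the hidden one.

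Fix $n\ge2$ and $m\ge n^{n+1}$. Put $\alpha=\ln2$ and $\rho=\lfloor m/n^2\rfloor$. Partition $[m]$ into pools $P$ and $P'$, where $|P|$ is the largest multiple of $n^n$ not exceeding $\alpha m$. Label the goods of $P$ by the vectors of $[n]^n$, using each vector equally often. Let $P_{i,j}$ be the set of goods whose label has $i$th coordinate $j$. Define
\[
\mathcal K_i=\big\{K\cup R:\ K\in\{P_{i,1},\dots,P_{i,n},P'\},\ R\subseteq[m],\ |R|\le\rho\big\},\qquad
\bar v_i(S)=\max_{K\in\mathcal K_i}|S\cap K| .
\]
Draw disjoint sets $T_1,\dots,T_n$ as follows. Independently, each good joins $T_i$ with probability $\theta=1/(n+2)$ for each $i$, and otherwise joins none of them. The actual valuations are
\[
v_i(S)=\max\{\bar v_i(S),\,|S\cap T_i|\}.
\]
Both $\bar v_i$ and $v_i$ are XOS, with clause coefficients in $\{0,1\}$.

\begin{lemma}\label{lem:baseline}
Every allocation $\mathcal Q$ satisfies $\big(\prod_i\bar v_i(Q_i)\big)^{1/n}\le\big(1+\frac7n\big)\,2^{-\ln2}\,\frac mn$.
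\end{lemma}
\begin{proof}
For each $i$, fix a set in $\mathcal K_i$ that attains $\bar v_i(Q_i)$. Suppose $k=xn$ of these have the form $P_{i,j}\cup R$, and the rest have the form $P'\cup R$. The $k$ sets $P_{i,j}$ involve different coordinates, so their union has size $|P|(1-(1-1/n)^k)$. By the inequality $(1-1/n)^{n-1}\ge1/e$ and concavity,
\[
1-(1-1/n)^k\ \le\ 1-e^{-xn/(n-1)}\ \le\ \tfrac n{n-1}(1-e^{-x}).
\]
If $k>0$, the average value of the agents in the first group is therefore at most
\[
\frac mn\Big(\frac1n+\frac n{n-1}\cdot\frac{\alpha(1-e^{-x})}x\Big)\ \le\ \Big(1+\frac7n\Big)\frac mn\cdot\frac{\alpha(1-e^{-x})}x .
\]
Here we used $\alpha(1-e^{-x})/x>1/3$. Next, $|P'|\le(1-\alpha+1/n)m$. If $k<n$, the average value in the second group is at most
\[
\frac mn\cdot\frac{1-\alpha+2/n}{1-x}\ \le\ \Big(1+\frac7n\Big)\frac mn\cdot\frac{1-\alpha}{1-x}.
\]
The AM-GM inequality within each group bounds the geometric mean by $(1+\frac7n)\frac mn e^{\varphi(x)}$, where
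\[
\varphi(x)=x\ln\frac\alpha x+(1-x)\ln\frac{1-\alpha}{1-x}+x\ln(1-e^{-x}),
\]
extended continuously to $[0,1]$. Writing $t=x/(e^x-1)$, we have on $(0,1)$
\[
\varphi'(x)=\ln\frac{\alpha(1-x)}{x(1-\alpha)}+\ln(1-e^{-x})+t,\qquad
\varphi''(x)=-\frac1{1-x}-\frac{1-2t+t^2e^x}x<0 .
\]
Since $\alpha=\ln2$, we get $\varphi'(\alpha)=0$. The maximum of $\varphi$ is thus $\varphi(\alpha)=-(\ln2)^2$.
\end{proof}

Say that a vector $d\in\mathbb R^m_{\ge0}$ \emph{exposes} agent $i$ if $d(T_i)>\max_{K\in\mathcal K_i}d(K)$.

\begin{lemma}\label{lem:hide}
A fixed vector $d$ exposes a fixed agent $i$ with probability at most $e^{-\rho/(2n+4)}$.
\end{lemma}
\begin{proof}
Let $R$ consist of the $\rho$ goods with the largest entries of $d$, and let $U=[m]\setminus R$. If some entry in $R$ is zero, then $d(T_i)\le d(R)$ and $d$ exposes no one. Otherwise rescale $d$ so that its entries are at least $1$ on $R$ and at most $1$ on $U$.

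Put $\xi=1/(n+1)$. The $n+1$ sets $P_{i,1},\dots,P_{i,n},P'$ partition $[m]$, so some $K\in\mathcal K_i$ has $d(K)\ge d(R)+\xi d(U)$. Exposure therefore implies
\[
Y:=d(T_i\cap U)-\xi d(U)-|R\setminus T_i|>0 .
\]
By independence,
\[
\E\big[e^{\xi Y}\big]=\Big(1-(1-\theta)(1-e^{-\xi})\Big)^{\rho}\prod_{g\in U}\Big(1+\theta(e^{\xi d_g}-1)\Big)e^{-\xi^2d_g}.
\]
For $g\in U$ we have $\theta(e^{\xi d_g}-1)\le\theta\xi(1+\xi)d_g=\xi^2d_g$, so each factor of the product is at most one. Also, $1-\theta\ge1/2$ and $1-e^{-\xi}\ge\xi/(1+\xi)=1/(n+2)$. Markov's inequality completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm:lower}}
Fix oracles for the baseline valuations. Let the oracles for $v_i$ return the baseline answer whenever it is a valid answer for $v_i$. We associate with each query a vector $d$, such that the baseline answer is valid unless $d$ exposes the queried agent. For a value or XOS query at $S$, take the indicator vector of $S$. For a demand query at $p\in\mathbb R^m$, take $d_g=\min\{1,\max\{0,1-p_g\}\}$. Indeed, every set $K$ satisfies
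\[
\max_S\big(|S\cap K|-p(S)\big)=d(K)+\sum_g\max\{0,-p_g\}.
\]
If $d$ does not expose $i$, then $v_i$ and $\bar v_i$ thus have the same maximum profit. Since $v_i\ge\bar v_i$, the baseline answer attains it.

Let $\gamma=1/(n^2(4n+8))$, and consider an algorithm that makes at most $e^{\gamma m}$ queries. Fix its random bits and run it on the baseline instance. This determines a sequence of queries and an output $\mathcal Q$, none of which depends on $T_1,\dots,T_n$. Append the $n$ value queries for $v_i(Q_i)$. By Lemma~\ref{lem:hide}, the probability that one of these queries exposes its agent is at most $(e^{\gamma m}+n)e^{-\rho/(2n+4)}$. For fixed $n$, this tends to $0$ as $m\to\infty$.

If no query exposes its agent, the algorithm behaves identically on the actual instance, and $v_i(Q_i)=\bar v_i(Q_i)$ for all $i$. Also, by the law of large numbers, with probability $1-o(1)$ every $T_i$ has at least $m/(n+3)$ goods. In that case $\NSW(\mathcal N)\ge m/(n+3)$. By Lemma~\ref{lem:baseline}, with probability $1-o(1)$,
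\[
\NSW(\mathcal N)\ \ge\ \frac{2^{\ln2}}{(1+3/n)(1+7/n)}\,\NSW(\mathcal Q).
\]
Choose $n$ so that the fraction exceeds $2^{\ln2}-\eps$. The probability bound is uniform in the algorithm's random bits. By averaging, for all large $m$ there is a fixed choice of $T_1,\dots,T_n$ on which the algorithm fails with probability greater than $1/2$.\qed

\section{Conclusion and Future Work}
For XOS valuations with demand and XOS queries, the best polynomial-time ratio for $\NSW$ lies between $2^{\ln2}\approx1.617$ and $e\approx2.718$. In particular, it is strictly worse than the ratio for utilitarian welfare. Its exact value is the main remaining question. Our analysis loses the factor $e$ even when every configuration is a single good, where the rounding itself loses nothing, so the same algorithm may admit a better bound.

Theorem~\ref{thm:lower} is specific to the three types of queries, whereas the bound of \cite{BKKN} holds for all communication protocols. It remains open whether polynomial communication suffices for the ratio $e/(e-1)+\eps$. Comparably small constants without XOS queries, or for subadditive valuations, would also be of interest.

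\appendix
\section{Missing Proofs from Section \ref{sec:phases}}

\subsection{Proof of Lemma \ref{lem:lp}}\label{app:lp}
By a fixed rule, replace each score $s_c$ with a multiple $\hat s_c$ of $\eps/2$ in $[s_c-\eps,s_c]$. For a rational number $\Lambda$, consider the following system in the variables $(u,p)$:
\[
p\ge0,\qquad\sum_iu_i+\sum_gp_g\le\Lambda,\qquad u_i+\lambda_c\cdot p\ge\hat s_c\quad\text{for all }i\text{ and }c\in\C_i .
\]
Given a point with $p\ge0$, test the inequalities for the configurations that Lemma~\ref{lem:price} lists for each agent. If all of them hold, then $u_i\ge\ln v_i(N_i)-p(N_i)-5\eps$ for all $i$. The bundles $N_i$ are disjoint, so $\sum_iu_i+\sum_gp_g\ge\OPT-5\eps n$. Hence, when $\Lambda<\OPT-5\eps n$, we find a violated inequality at every point. All inequalities have polynomial encoding length, so Fact~\ref{fact:gls} yields an infeasible subsystem in polynomial time.

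Run this procedure for every multiple $\Lambda$ of $\eps$ in $[-6\eps n,nB]$, abandoning a run when no violated inequality is found. One of these values, $\Lambda_0$, lies in $[\OPT-6\eps n,\ \OPT-5\eps n)$. Let $\C'$ be the polynomial-size set of all configurations generated, and restrict \eqref{eq:lp} to $\C'$, with scores $\hat s$. The dual of the restricted program is feasible, since we may take $u$ large, and it has no solution of value at most $\Lambda_0$. By strong duality the restricted program has an optimal solution $y$ of value greater than $\Lambda_0$, which we compute explicitly. Since $s\ge\hat s$, we have $\val(y)\ge\OPT-6\eps n$.\qed

\subsection{Proof of Lemma \ref{lem:fit}}\label{app:fit}
To sample for given weights $w$, apply Fact~\ref{fact:jsv} to the matrix $\bar A$ from the proof of Lemma~\ref{lem:entropy}, and keep the first $n$ rows of the permutation as $\sigma$. Then choose each $c_i$ independently, with probability proportional to $w_{c_i,\sigma(i)}$.

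To find the weights, identify anchorings with their indicator vectors $\chi\in\{0,1\}^{\cE}$, and define
\[
\Psi(u)=\ln\sum_\chi e^{u\cdot\chi}-u\cdot b\qquad\text{for }u\in\mathbb R^{\cE}.
\]
The vector $b$ is a fractional matching that covers every agent, in a bipartite multigraph with edge set $\cE$. It is therefore a convex combination of anchorings. Hence $\Psi\ge0$, while $\Psi(0)\le n\ln|\cE|$. The gradient of $\Psi$ is $\beta(u)-b$, where $\beta(u)$ is the vector of marginals for the weights $e^u$. The Hessian is the covariance matrix of $\chi$, whose norm is at most $\|\chi\|_2^2=n$.

Put $\zeta=\delta/(2|\cE|)$ and start from $u=0$. In each step, use the empirical marginals of polynomially many samples to obtain a vector $d$ with $\|d-\nabla\Psi(u)\|_2\le\zeta/4$ and $\|d\|_\infty\le1$. Stop if $\|d\|_2\le3\zeta/4$. Otherwise replace $u$ by $u-d/n$, which decreases $\Psi$ by at least
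\[
\frac{\nabla\Psi(u)\cdot d}n-\frac{\|d\|_2^2}{2n}\ \ge\ \frac{\|d\|_2}n\Big(\frac{\|d\|_2}2-\frac\zeta4\Big)\ \ge\ \frac{3\zeta^2}{32n}.
\]
So there are $O(n^2\zeta^{-2}\ln|\cE|)$ steps. By Hoeffding's inequality and a union bound, all the estimates are accurate with high probability. On stopping, $\|\beta(u)-b\|_1\le|\cE|\zeta=\delta/2$.

Throughout, $\|u\|_\infty$ is at most the number of steps. The weights $e^u$ can therefore be replaced by rationals of polynomial length with any inverse-polynomial relative error. We take this error small enough that it affects each estimate by much less than $\zeta/4$, and the final marginals by at most $\delta/2$ in $\ell_1$ norm.\qed

\end{document}
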